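\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\db}{\bar\partial}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Eigenvalues on singular and collapsing varieties]
{Eigenvalues of the Hodge Laplacian on singular and collapsing projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective variety with arbitrary singularities. We bound the
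eigenvalue counting function of the Hodge Laplacian on $X$ in terms of dimension and
degree, and prove Weyl's law. This extends estimates of Gromov and of Li and Tian from
functions to differential forms. We then collapse a projective manifold along
holomorphic maps with arbitrary singular fibres, and show that its positive spectrum
stays uniformly comparable, in every degree, to that of a flat torus. Ricci-flat metrics
collapsing in this way have no small eigenvalues. The main tool is an averaged
replacement for the restriction to a hypersurface.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{Historical overview}

Gromov \cite{Gro} proved that the degree of an algebraic set controls the number of small
eigenvalues of its Laplacian on functions. Li and Tian \cite{LT} obtained eigenvalue
bounds of Weyl type, again for functions, on any singular projective variety with the
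Fubini-Study metric. Much less is known for differential forms. Br\"uning and Lesch
\cite{BL} treated curves, and Bei \cite{Bei} treated the $\db$-Laplacian on forms of top
holomorphic degree. In general the metric is not of wedge type, and there is no lower
curvature bound with which to reduce forms to functions.

A similar difficulty occurs under collapse. Colbois and Courtois \cite{CC} found that
positive eigenvalues on forms may tend to zero while curvature and diameter stay bounded.
For a smooth fibration with shrinking fibres these small eigenvalues are counted by the
higher differentials of the Leray spectral sequence, see Mazzeo and Melrose \cite{MM} and
Forman \cite{For}. Lott \cite{Lott} developed the theory for bounded sectional curvature.
However, Calabi-Yau metrics \cite{Tos} and the K\"ahler-Ricci flow \cite{ST} typically
collapse along fibrations with singular fibres, and with unbounded curvature. Here
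uniform eigenvalue bounds are available for functions, see Guo, Phong, Song and Sturm
\cite{GPSS}. To our knowledge the question has remained open for forms.

\medskip
{\it In this article we solve both problems for forms of every degree, with no
restriction on the singularities of the variety or of the fibres.}

\subsection{Statement of the main results}

We write $\Delta=dd^*+d^*d$. On the regular part $X_{\rm reg}$ of a projective variety we
use the Fubini-Study metric and the Friedrichs extension of $\Delta$.

\begin{thm}\label{main1}
Let $X\subset\PP^N$ be an irreducible variety of dimension $m\geq1$, and let
$0\le p\le 2m$. Then $\Delta$ has discrete spectrum on $p$-forms, and the number
$N_p(\lambda)$ of eigenvalues in $[0,\lambda]$ has the following properties.
\begin{enumerate}
\item $N_p(\lambda)\le C(1+\lambda)^m$, where $C$ depends only on $m$ and $\deg X$.
\item As $\lambda\to\infty$,
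$\displaystyle N_p(\lambda)\sim\binom{2m}{p}\frac{\vol(X)}{(4\pi)^m\,m!}\,\lambda^m$.
\end{enumerate}
In particular, the heat operator is of trace class in every degree.
\end{thm}

For the second result let $Z$ be a connected projective manifold of dimension $m$. Let
$F_i:Z\to\PP^{N_i}$, $1\le i\le r$, be non-constant holomorphic maps whose product is an
embedding. We consider the K\"ahler forms
\begin{equation}\label{omega}
\omega_w=w_1u_1+\dots+w_ru_r,\qquad u_i=F_i^*\FS,\quad w_i>0 .
\end{equation}
Renumber so that $w_1\ge\dots\ge w_r$. Let $n_j$ be the dimension of the image of
$(F_1,\dots,F_j)$, with $n_0=0$, and put $m_j=n_j-n_{j-1}$. Our model is the flat torus
$$T_w=\prod_{j=1}^r\C^{m_j}\big/\sqrt{w_j}\,\mathbb Z^{2m_j}.$$
Let $\lambda^p_k$ denote the $k$-th \emph{positive} eigenvalue of $\Delta$ on $p$-forms.

\begin{thm}\label{main2}
There is a constant $C$, depending only on $Z$ and the $F_i$, such that
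$$C^{-1}\lambda^0_k(T_w)\le\lambda^p_k(Z,\omega_w)\le C\lambda^0_k(T_w)$$
for all weights $w$, all $k\ge1$ and all $0\le p\le 2m$.
\end{thm}

For example, let $F:Z\to\PP^N$ have image of dimension $n\ge1$ and let $\omega_Z$ be any
K\"ahler form. In the adiabatic limit $F^*\FS+\delta\omega_Z$, $0<\delta\le1$, the
eigenvalue $\lambda^p_k$ is uniformly comparable to
$\min\{k^{1/n},(k\delta^{n-m})^{1/m}\}$. The estimate for $k=1$ carries over to canonical
metrics.

\begin{cor}\label{main3}
Let $\mathcal C\subset H^{1,1}(Z,\mathbb R)$ be the convex cone spanned by finitely many
semi-ample classes. Fix a norm $|\cdot|$ on $H^{1,1}(Z,\mathbb R)$, a volume form
$\Omega$, and $q,K>1$. There is a constant $C$ such that the following hold for every $p$.
\begin{enumerate}
\item If $\omega$ is a K\"ahler form with $[\omega]\in\mathcal C$ and
$\omega^m/\int_Z\omega^m=f\Omega$, $\|f\|_{L^q(\Omega)}\le K$, then
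$C^{-1}\le|[\omega]|\cdot\lambda^p_1(Z,\omega)\le C$.
\item Every Ricci-flat K\"ahler form $\omega$ with $[\omega]\in\mathcal C$ satisfies
$$C^{-1}\le\lambda^p_1(Z,\omega)\cdot\operatorname{diam}(Z,\omega)^2\le C.$$
\end{enumerate}
Moreover, if $K_Z$ is semi-ample of positive Kodaira dimension, then $\lambda_1^p$ stays
bounded away from zero along any solution of the normalized K\"ahler-Ricci flow on $Z$.
\end{cor}

Thus the Li-Yau inequality holds for forms on these Calabi-Yau manifolds, with no lower
bound on the volume.

Our main tool resembles the device of Hilsum and Skandalis \cite{HS}, which Bei, Piazza and
Vertman \cite{BPV} used to prove the stability of $L^2$-invariants of stratified spaces.
A pullback that is unbounded on $L^2$ is replaced by the pullback along a submersion,
integrated against a Thom form. In \cite{BPV} the map is a homotopy equivalence. We average
the restriction to a hypersurface, moving in its linear system. The resulting
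bounds involve no curvature, and they allow an induction on the dimension.

\begin{remark}
The degree alone cannot bound the first positive eigenvalue in Theorem \ref{main1}, since
degenerations of the complex structure produce small eigenvalues already on functions,
see \cite{Cao}. We do not identify the limits of the eigenvalues in Theorem \ref{main2},
and we do not treat limit classes that are nef but not semi-ample.
\end{remark}

\subsection{Background and notation}

\begin{enumerate}
\item \textbf{K\"ahler operators.} On a compact K\"ahler manifold $(Y,\omega)$, possibly
disconnected, $L=\omega\wedge\cdot$ has adjoint $\Lambda$, and
$$[\Lambda,\partial]=i\db^*,\quad[\Lambda,\db]=-i\partial^*,\quad
[L,\partial^*]=i\db,\quad[L,\db^*]=-i\partial .$$
We put $D=i\partial\db$ and $\Box=\frac12\Delta$. Let $P$ be the harmonic projection, $G$
the Green operator of $\Box$, and $\G(Y,\omega)=\|G\|$ its norm on forms of all degrees.
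Cohomology classes carry the norm of their harmonic representatives.

\item \textbf{Hodge-Riemann relations.} Let $\dim Y=m$. A primitive form $\gamma$ of type
$(p,q)$ and degree $k$ satisfies
$$(m-k)!\,|\gamma|^2\,d\!\vol=\epsilon\,\gamma\wedge\bar\gamma\wedge\omega^{m-k},
\qquad\epsilon=i^{p-q}(-1)^{k(k-1)/2}.$$

\item \textbf{Counting functions.} $N(Y,\lambda)$ counts the eigenvalues of $\Delta$ in
$[0,\lambda]$ in all degrees, and $b(Y)=N(Y,0)$ is the total Betti number. For an open set
$U$, let $N^c(U,\lambda)$ be the largest dimension of a space of smooth forms, compactly
supported in $U$, on which $\|d\phi\|^2+\|d^*\phi\|^2\le\lambda\|\phi\|^2$.

\item \textbf{Change of metric.} On a closed manifold, a $K$-bi-Lipschitz change of metric
changes each eigenvalue by at most a factor depending on $K$ and the dimension \cite{Dod}.

\item \textbf{Constants.} $\FS$ represents $c_1(\mathcal O(1))$. The letters $c,C$ denote
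positive constants that may change from line to line.
\end{enumerate}

\section{Reformulating the problem using $\partial\db$-exact forms}

Let $(Y,\omega)$ be compact K\"ahler of dimension $m$. Let $E=\bigoplus E^k$ be the image
of $D$ on smooth forms. It does not depend on $\omega$. There is an orthogonal
decomposition
$$\Omega^*(Y)=\ker\Box\oplus E\oplus\partial^*E\oplus\db^*E\oplus D^*E,$$
and $\Box$ has the same spectrum on each of the last four summands. On $E$ we have
$DD^*=\Box^2$. Write a form as $\phi=h+\sigma+\rho$, with $h$ harmonic, $\sigma\in E$ and
$\rho$ in the last three summands. Then
\begin{equation}\label{rho}
\langle\Box\rho,\rho\rangle\le\|\partial\phi\|^2+\|\db\phi\|^2 .
\end{equation}

For $\alpha=D\gamma\in E^k$ and $\alpha'=D\gamma'\in E^{2m+2-k}$ put
$$B_Y(\alpha,\alpha')=\int_Y\gamma\wedge\bar\alpha'=\int_Y\alpha\wedge\bar\gamma'.$$
This is the archimedean height pairing of Arakelov theory, and it is independent of the
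metric. Its Lefschetz theory is known in that context, see \cite{Kun}. We prove what we
need. Set $E_0=\{\alpha\in E^{m+1}:L\alpha=0\}$.

\begin{lem}\label{height}
\begin{enumerate}
\item $|B_Y(\alpha,\alpha')|\le\G\|\alpha\|\|\alpha'\|$. If $\Box\alpha=\lambda\alpha$,
there is $\alpha'$ with $\|\alpha'\|=\|\alpha\|$ and
$B_Y(\alpha,\alpha')=\|\alpha\|^2/\lambda$.
\item An eigenspace of $\Box$ on $E$ either lies in $E_0$, or contains a homogeneous
$\alpha\ne0$ with $\|L\alpha\|\ge\|\alpha\|$.
\item If $\alpha\in E_0$, then $\gamma=\Lambda\alpha=-D^*G\alpha$ is primitive,
$L\gamma=\alpha$ and $\|\gamma\|=\|\alpha\|$. If $\alpha,\alpha'\in E_0$ have the same
pure type, then $|B_Y(\alpha,\alpha')|=|\langle G\alpha,\alpha'\rangle|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1) take $\gamma=D^*G^2\alpha$, respectively $\alpha'=\lambda^{-1}D(*\alpha)$.

For $\alpha\in E$ the K\"ahler identities give
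$$\db\Lambda\alpha=i\partial^*\alpha=-\db D^*G\alpha,\qquad
\partial\Lambda\alpha=-i\db^*\alpha=-\partial D^*G\alpha .$$
Hence $\Lambda_E:=\Lambda+D^*G$ maps $E$ to $E$. Since $D^*E\perp E$, it is the adjoint
of $L|_E$. Moreover $[L,D^*]=\db^*\db-\partial\partial^*$, which equals $-\Box$ on $E$.
Therefore $[L,\Lambda_E]=k-m-1$ on $E^k$, and each eigenspace is a unitary
$\mathfrak{sl}_2$-module centred in degree $m+1$. A lowest weight vector of weight $-j$
has $\|L\alpha\|^2=j\|\alpha\|^2$. This proves (2), and shows that $\Lambda_E=0$ on $E_0$.

The first part of (3) now follows from the pointwise Lefschetz decomposition. For the
second, $\alpha=-DG\gamma$ gives
$$B_Y(\alpha,\alpha')=-\int_Y G\gamma\wedge\overline{\Lambda\alpha'}\wedge\omega
=-\epsilon^{-1}\langle G\alpha,\alpha'\rangle.\qedhere$$
\end{proof}

\begin{lem}\label{variation}
Let $\eta$ be a closed real $(1,1)$-form, and let $\alpha\in E$ be a homogeneous unit
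eigenform of $\Box$ with eigenvalue $\lambda=1/\G(Y,\omega)$. The function
$x\mapsto\G(Y,\omega+x\eta)$ is locally Lipschitz. If it is differentiable at $0$, its
derivative is
$$V(\eta)=-\lambda^{-2}\langle\eta\wedge D^*\alpha,\alpha\rangle .$$
\end{lem}

\begin{proof}
$\G$ is the supremum over $\alpha\in E$ of
$\min\{\|\beta\|^2:\db\beta=\alpha\}/\|\alpha\|^2$. This gives the Lipschitz property. It
also shows that $\G$, where differentiable, has the same derivative as the quotient of any
maximizer $\alpha$.

Diagonalizing $\eta$ at each point, one sees that the derivative of $\|\phi\|^2$ is
$\langle A\phi,\phi\rangle$, with $A=[\Lambda,\eta\wedge\cdot]$. The minimizer is
$\beta=\lambda^{-1}\db^*\alpha$, so the derivative of the quotient is
$\langle A\beta,\beta\rangle-\lambda^{-1}\langle A\alpha,\alpha\rangle$. We have
$L\beta=\lambda^{-1}\db^*L\alpha$ and $\Lambda\beta=\lambda^{-1}\db^*\Lambda_E\alpha$,
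whence $\db\Lambda\beta=\Lambda_E\alpha$. Since $\db$ commutes with $\eta\wedge\cdot$,
\begin{align*}
\lambda\langle A\beta,\beta\rangle
&=\langle\eta\wedge\alpha,L\alpha\rangle-\langle\eta\wedge\Lambda_E\alpha,\alpha\rangle,\\
\langle A\alpha,\alpha\rangle
&=\langle\eta\wedge\alpha,L\alpha\rangle-\langle\eta\wedge\Lambda\alpha,\alpha\rangle .
\end{align*}
Subtract, and use $\Lambda\alpha-\Lambda_E\alpha=-\lambda^{-1}D^*\alpha$.
\end{proof}

The next consequence is needed only for Corollary \ref{main3}. On Riemann surfaces,
estimates of this kind appear in \cite{Liu}.

\begin{lem}\label{potential}
If $\omega+D\varphi$ is K\"ahler, then
$\G(Y,\omega+D\varphi)\le\G(Y,\omega)+2\osc\varphi$.
\end{lem}

\begin{proof}
By Stokes' theorem,
$V(D\varphi)=-\lambda^{-2}\int\varphi\,D(D^*\alpha\wedge*\bar\alpha)$. The Leibniz rule
splits $D(D^*\alpha\wedge*\bar\alpha)$ into four terms, each of $L^1$-norm at most
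$\lambda^2$. Hence $|V(D\varphi)|\le4\sup|\varphi|$. Subtract a constant from $\varphi$
and integrate along $\omega+xD\varphi$, $0\le x\le1$.
\end{proof}

\section{A Hilsum-Skandalis-type replacement of a restriction}

Let $F:Y\to\PP^N$ be holomorphic, put $u=F^*\FS$, and suppose that $wu\le\omega$ for some
$w>0$. Let $\mathcal P_l$ be the space of homogeneous polynomials of degree $l$. We give
it the unitarily invariant Gaussian measure for which the Fubini-Study norm $|s(x)|^2$ has
mean $1$ at each $x\in\PP^N$.

Call $s\in\mathcal P_l$ \emph{transversal} if $s\circ F$ vanishes transversally. By
Bertini's theorem this holds on an open set of full measure. We denote the zero set, which
may be empty, by $\iota_s:H_s\hookrightarrow Y$, and give it the induced metric. The
Poincar\'e-Lelong formula reads
\begin{equation}\label{PL}
[H_s]=lu+D\psi_s,\qquad\psi_s=\tfrac1{2\pi}\log|s|^2\circ F .
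\end{equation}

Restriction to a single $H_s$ is unbounded on $L^2$. However, the incidence variety
$\mathcal U=\{(y,s):s(F(y))=0\}$ is a vector bundle over $Y$, so $\mathcal U\to Y$ is a
submersion. The role of the Thom form is played by a probability measure $\nu$ on
$\mathcal P_l$ with bounded density relative to the Gaussian. For a family
$\phi=(\phi_s)$ of forms on the $H_s$ put
$$\tn{\phi}^2=\frac wl\int\|\phi_s\|^2_{L^2(H_s)}\,d\nu(s).$$

\begin{prop}\label{HS}
The following hold with constants that depend only on $m$ and $\nu$. For the Gaussian
measure they depend only on $m$.
\begin{enumerate}
\item $\tn{\phi|_H}\le C\|\phi\|$ for every form $\phi$ on $Y$, and
$\int|\psi_s(y)|\,d\nu(s)\le C$ for every $y\in Y$.
\item Let $l=1$, and let $\nu$ be smooth, with compact support in the transversal set. For
a smooth family $\phi$, the current
$$\Pi\phi=w\int(\iota_s)_*\phi_s\,d\nu(s)$$
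is a smooth form, and $\|\Pi\phi\|\le C\tn{\phi}$. The map $\Pi$ has bidegree $(1,1)$ and
commutes with $\partial$, $\db$ and $L$.
\item In the situation of (2), $\Pi(\phi|_H)=w(u+D\psi)\wedge\phi$ for forms $\phi$ on
$Y$. Here $\psi$ is smooth, $|\psi|\le C$ and $|d\psi|\le Cw^{-1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove (1) for the Gaussian. Then $|s(x)|^2$ is exponentially distributed at
each point, which gives the bound on $\psi_s$. The mean of $\psi_s$ is constant, so by
\eqref{PL} the mean of $[H_s]$ is $lu$, as in \cite{SZ}. Hence
$$\tn{\phi|_H}^2\le\int_Y|\phi|^2\,wu\wedge\frac{\omega^{m-1}}{(m-1)!}\le m\|\phi\|^2 .$$

In (2), regard $\nu$ as a form of top degree on $\mathcal P_1$. Then $\Pi\phi$ is the
integral of $w\,\nu\wedge\phi$ along the fibres of $\mathcal U\to Y$, so it is smooth. The
commutation rules hold for each $(\iota_s)_*$, and the estimate is dual to (1).

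For (3) put $\psi=\int\psi_s\,d\nu$. It is the pullback of a function on $\PP^N$ that
depends only on $\nu$. This function is smooth, because a unitary motion of the point can
be transferred to the smooth measure $\nu$. Finally use $wu\le\omega$.
\end{proof}

\section{Counting eigenvalues}

\subsection{Reduction to a hypersurface}

\begin{prop}\label{induction}
Let $Y$ be a compact complex manifold of dimension at most $m$, with a K\"ahler form
$\omega=\sum_{i=1}^rw_iF_i^*\FS$, $w_i>0$. There are $\kappa,C\ge1$, depending only on $m$
and $r$, such that for all $\lambda>0$
$$N(Y,\lambda)\le b(Y)+C\sum_{i=1}^r\int N(H_s,\kappa\lambda)\,d\nu_i(s).$$
Here $\nu_i$ is the Gaussian measure on polynomials of degree
$l_i=\lceil\kappa\lambda w_i\rceil$ on $\PP^{N_i}$.
\end{prop}

\begin{proof}
We may assume $\dim Y=m\geq1$. An eigenform in $E^k$ has two partners in degree $k-1$ and
one in degree $k-2$. So at least half of the positive spectrum in $[0,\lambda]$ lies
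outside degree $m$. Apply the Hodge star and the Lefschetz decomposition. We find a type
$(p,q)$ with $k=p+q<m$ such that the span $S$ of the primitive $(p,q)$-eigenforms with
eigenvalue at most $\lambda$ satisfies
$$\dim S\ge c\,(N(Y,\lambda)-b(Y)).$$
For $\gamma\in S$ put
$\Xi(\gamma)=\epsilon\,\gamma\wedge\bar\gamma\wedge\omega^{m-k-1}/(m-k)!$. The Hermitian
forms $Q_i(\gamma)=w_i\int_Yu_i\wedge\Xi(\gamma)$ add up to $\|\gamma\|^2$, and
$|Q_i(\gamma)|\le C\|\gamma\|^2$. Choose $i$ with $\tr Q_i\ge\dim S/r$, and drop the index.

Let $S_s\subset S$ consist of the $\gamma$ whose restriction to $H_s$ is orthogonal to all
eigenforms with eigenvalue at most $\kappa\lambda$. Its codimension is at most
$N(H_s,\kappa\lambda)$. By \eqref{PL},
$$Q(\gamma)=\frac wl\int_{H_s}\Xi(\gamma)-\frac wl\int_Y\psi_s\,D\Xi(\gamma).$$
For $\gamma\in S_s$ decompose $\gamma|_{H_s}=\sigma+\rho$ as in \eqref{rho}. Since
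$\sigma$ is exact, $\int_{H_s}\Xi(\sigma)=0$. The first integral is therefore at most
$C\|\rho\|\,\|\gamma\|_{H_s}$ in absolute value. By \eqref{rho},
$\frac12\kappa\lambda\|\rho\|^2\le\|\partial\gamma\|_{H_s}^2+\|\db\gamma\|_{H_s}^2$. It
follows that $Q\le CR_s$ on $S_s$, where
\begin{align*}
R_s(\gamma)={}&\frac{w}{l\sqrt\kappa}\Bigl(\|\gamma\|^2_{H_s}
+\lambda^{-1}\|\partial\gamma\|^2_{H_s}+\lambda^{-1}\|\db\gamma\|^2_{H_s}\Bigr)\\
&+\frac wl\int_Y|\psi_s|\Bigl(\lambda|\gamma|^2+|\partial\gamma|^2+|\db\gamma|^2
+\lambda^{-1}|D\gamma|^2\Bigr).
\end{align*}
The Hermitian form $R_s$ is defined and non-negative on all of $S$. Hence
$$\frac{\dim S}{r}\le\tr Q\le C\tr_SR_s+C\,N(H_s,\kappa\lambda).$$
By Proposition \ref{HS}(1) and $w\lambda/l\le1/\kappa$, the mean of $\tr_SR_s$ is at most
$C\kappa^{-1/2}\dim S$. For large $\kappa$ this term is absorbed in the left hand side.
\end{proof}

Now let $Z$ and $\omega_w$ be as in \eqref{omega}, and fix $\lambda_0>0$. Apply the
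proposition $m$ times, noting that $N=b$ in dimension zero. We obtain
\begin{equation}\label{bounded}
N\Bigl(\bigl(Z,\textstyle\sum w_i(g_i\circ F_i)^*\FS\bigr),\lambda_0\Bigr)\le C
\quad\text{for all }0<w_i\le1,\ g_i\in\mathrm{PGL}_{N_i+1}(\C).
\end{equation}
Indeed, only Betti numbers of intersections of $Z$ with at most $m$ hypersurfaces of degree
at most $\lceil\kappa^m\lambda_0\rceil$ occur, and the $g_i$ permute these hypersurfaces.
By the Milnor-Thom bound, $C$ depends only on $\lambda_0$, on the $N_i$, and on the degrees
of equations defining $Z$ in $\prod\PP^{N_i}$.

\subsection{Localization}

Given $\lambda>0$, cover $\PP^{N_i}$ as follows. If $\lambda w_i<1$, use $\PP^{N_i}$
itself. Otherwise use the balls of radius $\frac1{10}(\lambda w_i)^{-1/2}$ about a maximal
$\frac1{20}(\lambda w_i)^{-1/2}$-separated set. We call the products of these sets
\emph{boxes}.

\begin{prop}\label{local}
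For every open $U\subset Z$ we have
$$N^c(U,\lambda)\le C\cdot\#\{\text{boxes that meet }U\}.$$
The constant depends only on the $N_i$ and on the degrees of equations defining $Z$.
\end{prop}

\begin{proof}
Rescale so that $\lambda=1$. Choose functions $\chi_j$ supported in the boxes, with
$\sum\chi_j^2=1$ and $\sum|d\chi_j|^2\le C_0$. For $q(\phi)=\|d\phi\|^2+\|d^*\phi\|^2$ we
have the localization formula
\begin{equation}\label{IMS}
\sum_jq(\chi_j\phi)=q(\phi)+\int\sum_j|d\chi_j|^2|\phi|^2 .
\end{equation}
By the min-max principle it suffices to bound $N^c(Z\cap\text{box},2+C_0)$ for each box.

If $w_i\ge1$, let $g_i$ be the dilation by $\sqrt{w_i}$ in the affine chart centred at the
centre of the $i$-th ball. On the doubled ball, $w_i\FS$ is uniformly equivalent to
$g_i^*\FS$. If $w_i<1$, let $g_i$ be the identity. Using a cutoff function we find a
Riemannian metric on $Z$ that agrees with $\omega_w$ on the box and is uniformly equivalent
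to $\sum\min(w_i,1)(g_i\circ F_i)^*\FS$ everywhere. The bound follows from \eqref{bounded}
and \cite{Dod}.
\end{proof}

The boxes have bounded diameter for the weights $1+\lambda w_i$. By Lelong's lower bound
for the volume of an analytic set in a ball, the number of boxes meeting $Z$ is at most
$C\int_Z(\sum(1+\lambda w_i)u_i)^m$. A monomial $u_1^{k_1}\cdots u_r^{k_r}$ vanishes unless
$k_1+\dots+k_j\le n_j$ for all $j$. For $w_1\ge\dots\ge w_r$ we conclude that
\begin{equation}\label{count}
N\bigl((Z,\omega_w),\lambda\bigr)\le C\,\mathcal V(\lambda),\qquad
\mathcal V(\lambda):=\prod_{j=1}^r(1+\lambda w_j)^{m_j}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
Passing to the linear span, we may assume $N<m+\deg X$. Let $F_1:Z\to X$ be a projective
resolution that is an isomorphism over $X_{\rm reg}$, and let $F_2$ embed $Z$ in
$\PP^{N_2}$. The varieties of given dimension and degree form a family of finite type.
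Resolving generic fibres and using Noetherian induction, we can bound $N_2$ and the degrees
of the equations of $Z\subset\PP^N\times\PP^{N_2}$ in terms of $m$ and $\deg X$.

Let $U\subset X_{\rm reg}$ be open and $\lambda\ge1$. Consider a finite-dimensional space
of forms, compactly supported in $U$, on which $q\le\lambda\|\cdot\|^2$. For small $\delta$
it satisfies $q\le2\lambda\|\cdot\|^2$ in the metric $u_1+\delta u_2$, and the boxes are
products of a ball with $\PP^{N_2}$. Proposition \ref{local} and Lelong's bound on $X$ give
\begin{equation}\label{sing}
N^c(U,\lambda)\le C\lambda^m\vol\{x\in X:\operatorname{dist}_{\PP^N}(x,U)\le\lambda^{-1/2}\}.
\end{equation}
Compactly supported forms are a form core of the Friedrichs extension. So the case
$U=X_{\rm reg}$ proves discreteness and (1).

The lower bound in (2) follows from Weyl's law for the Dirichlet problem on smooth domains
exhausting $X_{\rm reg}$. For the upper bound let $U_\delta\subset X_{\rm reg}$ be the set
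of points within ambient distance $\delta$ of the singular locus. Apply \eqref{IMS} with
two functions, one supported in $U_\delta$ and one in a smooth domain
$\Omega\Subset X_{\rm reg}$. This bounds $N_p(\lambda)$ by the Dirichlet counting function
of $\Omega$ at $\lambda+C_\delta$, plus $N^c(U_\delta,\lambda+C_\delta)$. By \eqref{sing},
the second term contributes at most $C\vol(U_{2\delta})$ to
$\limsup\lambda^{-m}N_p(\lambda)$. This tends to zero with $\delta$.
\end{proof}

\section{Absence of small eigenvalues}

The bound \eqref{count} still allows a bounded number of very small positive eigenvalues.
We now exclude them.

\subsection{Cohomological preliminaries}

\begin{lem}\label{split}
Let $Y$ be a projective manifold with a K\"ahler form, and let $\iota:H\to Y$ be the
transversal preimage of a hyperplane under $F:Y\to\PP^N$. Then
$$H^*(H)=\im\iota^*\oplus\ker\iota_* .$$
The sum is orthogonal, and both summands are bigraded and stable under $L$. In particular,
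if $x\in H^*(Y)$ and $[F^*\FS]\cdot x=0$, then $\iota^*x=0$.
\end{lem}

\begin{proof}
The universal hyperplane section is a projective bundle over $Y$. Its cohomology is
generated by $H^*(Y)$ and by a class that vanishes on $H$. By the global invariant cycle
theorem \cite[4.1.1]{Del}, $\im\iota^*$ is therefore the space of monodromy invariants.
Monodromy commutes with $L$ and the grading, hence with $\Lambda$. So $\im\iota^*$ is
bigraded and stable under $L$ and $\Lambda$, and thus under the Hodge star. Its annihilator
$\ker\iota_*$ for the intersection pairing is then its orthogonal complement. The last
claim follows from $\iota_*\iota^*x=[F^*\FS]\cdot x$.
\end{proof}

By a \emph{family} we mean a proper holomorphic submersion $\mathcal Y\to T$, together with
holomorphic maps $F_i:\mathcal Y\to\PP^{N_i}$, $1\le i\le r$, whose product embeds each
fibre $Y_t$. Constant maps are now allowed. We define $\omega_w$ on $Y_t$ by \eqref{omega}.
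The next lemma is related to the norm estimates of \cite{CKS}, but has a direct proof.

\begin{lem}\label{range}
Suppose $w_1=\max w_i$. Every $y\in u_1\cdot H^*(Y_t)$ can be written as $y=u_1x$ with
$\|x\|\le Cw_1\|y\|$ in the metric $\omega_w$. The constant is independent of $w$ and
locally uniform in $t$.
\end{lem}

\begin{proof}
By scaling we may assume $w_1=1$. Write $Y=Y_t$. Let $S$ be one of the spaces $\ker u_1$,
$\im u_1$, $H^*(Y)$, and let $\ell=\dim S$. Fix a generator $v_S$ of
$\bigwedge^\ell S\subset H^*(Y)^{\otimes\ell}=H^*(Y^\ell)$. We claim that $\|v_S\|$ is
non-increasing in each $w_i$.

Denote again by $u_i$ and $\omega$ the sums of the pullbacks to $Y^\ell$. The class
$v=v_S$ has pure type. Since the $u_i$ act nilpotently on $S$, they all annihilate $v$.
Hence $v=\omega^jv_0$ with $v_0$ primitive, where $j=\deg v-\dim Y^\ell\ge0$. We have
$\|v\|^2=c\,\epsilon\int v\wedge\bar v_0$ with $c>0$ independent of $w$. Differentiating
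the relation $v=\omega^jv_0$ gives
$$\frac{\partial}{\partial w_i}\|v\|^2
=-jc\,\epsilon\int_{Y^\ell}u_i\,\omega^{j-1}v_0\,\bar v_0
=-jc\,\epsilon\int_H\omega^{j-1}v_0\,\bar v_0 .$$
Here $H\subset Y^\ell$ is a transversal hyperplane section in the class $u_i$. Lemma
\ref{split} gives $v|_H=0$, which says that $v_0|_H$ is primitive. The claim follows from
the Hodge-Riemann relations on $H$. For $S=H^*(Y)$ we have $j=0$, so the norm is constant.

The product of the non-zero singular values of $u_1$ is a fixed multiple of
$$\|v_{\ker u_1}\|\,\|v_{\im u_1}\|\,/\,\|v_{H^*(Y)}\|.$$
It is therefore at least its value at $w=(1,\dots,1)$, which is positive and continuous in
$t$. Each singular value is at most $C$, because $0\le u_1\le\omega_w$. So each non-zero
one is bounded below.
\end{proof}

\subsection{The uniform spectral gap}

\begin{thm}\label{gap}
For every family and every $t_0\in T$ there is a constant $C$ such that
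$\G(Y_t,\omega_w)\le C\max_iw_i$ for all $w$ and all $t$ near $t_0$.
\end{thm}

\begin{proof}
We use induction on the fibre dimension $m$ and, for fixed $m$, on $r$. The case $m=0$ is
trivial, and $r=1$ follows by scaling and continuity. By symmetry and scaling we may assume
$w_1=\tau\ge1=\max_{i\ge2}w_i$. Write
$$Y=Y_t,\qquad\omega=a+\tau u,\qquad u=u_1,\qquad a=\sum_{i\ge2}w_iu_i .$$
At $\tau=1$ two weights agree, and the Segre embedding merges the two corresponding maps.
The induction on $r$ gives
\begin{equation}\label{ind1}
\G(Y,a+u)\le C .
\end{equation}

For each $i$ choose a smooth probability measure $\nu_i$, supported near a linear form on
$\PP^{N_i}$ that is transversal for $Y_{t_0}$. Choose a second such measure $\nu_1'$ for
$i=1$, so that $W=H_s\cap H_{s'}$ is a transversal intersection for all $s,s'$ in the
supports of $\nu_1,\nu_1'$. If the supports are small and $t$ is near $t_0$, the induction
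on $m$ gives, for all these submanifolds and all $\tau\ge1$,
\begin{equation}\label{ind2}
\G(H_s,a+\tau u)\le C\tau,\qquad\G(W,a+\tau u)\le C\tau .
\end{equation}

\noindent\textbf{Step 1) Small eigenvalues occur only in $E_0$.}
Let $\alpha,\alpha'\in E$. Proposition \ref{HS}(3) gives
$$w_iB_Y(u_i\wedge\alpha,\alpha')
=w_i\int B_{H_s}(\alpha|_{H_s},\alpha'|_{H_s})\,d\nu_i-w_i\int_Y\psi\,\alpha\wedge\bar\alpha'.$$
Sum over $i$. Lemma \ref{height}(1), \eqref{ind2} and Proposition \ref{HS}(1) yield
$$|B_Y(L\alpha,\alpha')|\le C_1\tau\|\alpha\|\|\alpha'\|.$$
By Lemma \ref{height}(1) and (2), every eigenspace of $\Box$ on $E$ with eigenvalue below
$1/(C_1\tau)$ lies in $E_0$.

\medskip\noindent\textbf{Step 2) Choice of an eigenform.}
Suppose the theorem fails. Then $\G/\tau\to\infty$ along a sequence of data $(t,a,\tau)$
with $t\to t_0$. As a function of $\tau$, the quotient $\G/\tau$ is locally Lipschitz, and
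it is bounded at $\tau=1$ by \eqref{ind1}. After decreasing each $\tau$, we may therefore
assume also that $\partial_\tau(\G/\tau)$ exists and is positive. All limits below are
taken along this sequence.

Put $\lambda=1/\G$, so that $\tau\lambda\to0$. By Step 1 there is a unit eigenform
$\alpha\in E_0$ of pure type with $\Box\alpha=\lambda\alpha$. By Lemma \ref{height}(3),
$\gamma=\Lambda\alpha$ is a primitive unit form of degree $m-1$, and
$$L\gamma=\alpha,\qquad\|\partial\gamma\|^2=\|\db\gamma\|^2=\|D\gamma\|=\lambda .$$
Put $\Theta_i=w_i\,\epsilon\int_Yu_i\wedge\gamma\wedge\bar\gamma$. These numbers are
bounded and add up to $1$. In Lemma \ref{variation} we have $V(w_iu_i)=\Theta_i/\lambda$.
So $\partial_\tau(\G/\tau)>0$ means $\Theta_1>1$, that is,
\begin{equation}\label{negative}
\Theta_2+\dots+\Theta_r<0 .
\end{equation}

\noindent\textbf{Step 3) Replacing $\gamma$ by harmonic forms on hypersurfaces.}
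Let $\nu$ be one of the chosen measures, and let $i$ be its index. Decompose
$\gamma|_{H_s}=h_s+\sigma_s+\rho_s$ as in \eqref{rho}. These forms depend smoothly on $s$,
since the spaces of harmonic forms have constant dimension. By \eqref{rho}, \eqref{ind2}
and Proposition \ref{HS}(1),
$$\tn{\rho}^2\le C\tau\lambda\to0,\qquad
\sigma_s=\partial(\partial^*G\sigma_s),\quad\tn{\partial^*G\sigma}^2\le C\tau .$$
As $L\gamma$ is exact, $Lh_s=0$. Thus $h_s$ is primitive of middle degree on $H_s$, and
$$\epsilon\int_{H_s}\gamma\wedge\bar\gamma
=\|h_s\|^2+O\bigl(\|\rho_s\|\,\|\gamma\|_{H_s}\bigr).$$
We have $\|D(\gamma\wedge\bar\gamma)\|_{L^1}\le4\lambda$. So \eqref{PL} and Proposition
\ref{HS}(1) give
\begin{equation}\label{mass}
\int\bigl|\,w_i\|h_s\|^2-\Theta_i\,\bigr|\,d\nu\longrightarrow0 .
\end{equation}
In particular $\liminf\Theta_i\ge0$. By \eqref{negative}, for $i\ge2$ we get
$\Theta_i\to0$, and hence $\tn{h}\to0$.

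Introduce the norm $\|\phi\|_*^2=\lambda\langle G\phi,\phi\rangle+\|P\phi\|^2$ on $Y$. It
satisfies
$$\|\phi\|_*\le\|\phi\|,\qquad\|\partial\phi\|_*\le\sqrt\lambda\,\|\phi\|,\qquad
\|\alpha\|_*=1.$$
By Proposition \ref{HS},
$$w_iu_i\wedge\gamma-\Pi h=\Pi\rho+\partial\,\Pi(\partial^*G\sigma)
-\sqrt{-1}\,w_i\bigl(\partial(\db\psi\wedge\gamma)+\db\psi\wedge\partial\gamma\bigr),$$
and each term on the right has $*$-norm $O(\sqrt{\tau\lambda})$. For $i\ge2$ it follows
that $\|w_iu_i\wedge\gamma\|_*\to0$. Since $\alpha=\sum w_iu_i\wedge\gamma$, we conclude
that for $\nu=\nu_1$ and for $\nu=\nu_1'$
\begin{equation}\label{approx}
\|\tau u\wedge\gamma-\alpha\|_*\to0,\qquad\|\Pi h-\alpha\|_*\to0 .
\end{equation}

\noindent\textbf{Step 4) Removing the invariant part.}
Let $\nu$ be $\nu_1$ or $\nu_1'$. By Lemma \ref{split} write $h_s=f_s+e_s$, where $f_s,e_s$
are primitive harmonic forms with $[f_s]\in\im\iota_s^*$ and $(\iota_s)_*[e_s]=0$. We claim
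that $\tn{f}\to0$.

Put $y_s=(\iota_s)_*[h_s]\in u\cdot H^{m-1}(Y)$. For a unit harmonic $(m-1)$-form $z$ on
$Y$, formula \eqref{PL} gives
$$\tau\int_Yy_s\wedge z=\int_Y\tau u\wedge\gamma\wedge z
+\tau\int_Y\psi_s\,D\gamma\wedge z-\tau\int_{H_s}\rho_s\wedge z .$$
The first term tends to zero by \eqref{approx}, since $P\alpha=0$. The other two have
$L^1(\nu)$-norms at most $C\tau\lambda$ and $C\tn{\rho}$. Letting $z$ run through an
orthonormal basis, we get $\tau\|y_s\|\to0$ in $L^1(\nu)$.

By Lemma \ref{range}, $y_s=ux_s$ with $\|x_s\|\le C\tau\|y_s\|$. By Lemma \ref{split},
$\iota_s^*x_s=[f_s]$. Therefore
$$\tau\|f_s\|^2=\tau\,\epsilon\int_Yy_s\wedge\bar x_s\le C(\tau\|y_s\|)^2,$$
which tends to zero in measure. Also $\tau\|f_s\|^2\le\tau\|h_s\|^2$, and these functions
are uniformly integrable by \eqref{mass}. This proves the claim.

Write $\zeta=\Pi e$ for the measure $\nu_1$, and $\zeta'=\Pi'e'$ for $\nu_1'$. Both are
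exact, have the type of $\alpha$, and are annihilated by $L$. So they lie in $E_0$. By
\eqref{approx} and the claim, $\|\zeta-\alpha\|_*$ and $\|\zeta'-\alpha\|_*$ tend to zero.
Lemma \ref{height}(3) now gives
\begin{equation}\label{large}
\lambda\,|B_Y(\zeta,\zeta')|=\lambda\,|\langle G\zeta,\zeta'\rangle|\longrightarrow1 .
\end{equation}

\noindent\textbf{Step 5) Comparison with the metric $a+u$.}
We have $u\cdot[e_s]=\iota_s^*(\iota_s)_*[e_s]=0$. As $[e_s]$ is primitive for $a+\tau u$,
it is also primitive for $a+u$. Let $\hat e_s$ be its harmonic representative for $a+u$. By
the Hodge-Riemann relations,
$$\|\hat e_s\|^2_{a+u}=\epsilon\int_{H_s}e_s\wedge\bar e_s=\|e_s\|^2_\omega,
\qquad\text{and}\qquad\int\|e_s\|_\omega^2\,d\nu_1\le C/\tau .$$
Put $\hat\zeta=\Pi\hat e\in E$, and define $\hat e'_{s'}$ and $\hat\zeta'$ in the same way.
Proposition \ref{HS}(2), applied to the metric $a+u$ with weight $1$, shows that
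$\hat\zeta$ and $\hat\zeta'$ have norm at most $C\sqrt\tau$ in that metric. By \eqref{ind1},
\begin{equation}\label{hat}
|B_Y(\hat\zeta,\hat\zeta')|\le C\tau .
\end{equation}

Since $u\cdot[e_s]=0$, Lemma \ref{split} for $W\subset H_s$ shows that $e_s$ and $\hat e_s$
restrict to exact forms on $W$. These have pure type, so they are $\partial\db$-exact. The
same holds for the primed forms. We claim that
\begin{equation}\label{reduce}
B_Y(\zeta,\zeta')-B_Y(\hat\zeta,\hat\zeta')
=\tau^2\iint\bigl(B_W(e_s,e'_{s'})-B_W(\hat e_s,\hat e'_{s'})\bigr)\,d\nu_1\,d\nu_1' .
\end{equation}
Indeed, write $e_s-\hat e_s=D\xi_s$ and $e'_{s'}-\hat e'_{s'}=D\xi'_{s'}$, with smooth
dependence on the parameters. The left hand side is
$\int_Y(\Pi\xi\wedge\overline{\Pi'e'}+\Pi\hat e\wedge\overline{\Pi'\xi'})$. Integration
along the fibres commutes with restriction to $H_s$. So this equals
$$\tau^2\iint\Bigl(\int_W\xi_s\wedge\overline{e'_{s'}}
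+\hat e_s\wedge\overline{\xi'_{s'}}\Bigr)\,d\nu_1\,d\nu_1',$$
which is the right hand side.

Finally apply Proposition \ref{HS}(1) to $W\subset H_s$, once in each metric:
$$\iint\|e_s|_W\|^2_\omega\,d\nu_1\,d\nu_1'\le C\tau^{-2},\qquad
\iint\|\hat e_s|_W\|^2_{a+u}\,d\nu_1\,d\nu_1'\le C\tau^{-1}.$$
The primed forms obey the same bounds. By \eqref{ind2}, $B_W$ has norm at most $C\tau$ for
$\omega$, and at most $C$ for $a+u$. So both terms on the right of \eqref{reduce} are
$O(\tau)$. With \eqref{hat} we get $|B_Y(\zeta,\zeta')|\le C\tau$. Since $\tau\lambda\to0$,
this contradicts \eqref{large}.
\end{proof}

\subsection{Proof of the comparison with the torus}

\begin{proof}[Proof of Theorem \ref{main2}]
The counting function of $T_w$ on functions is comparable to $\mathcal V$, and
$\lambda_1^0(T_w)=4\pi^2/w_1$. Since $m_1\ge1$, we have
$\mathcal V(K\lambda)\ge c'K\mathcal V(\lambda)$ whenever $K\ge1$ and $\lambda\ge c/w_1$,
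with $c'$ depending only on $c$.

Let $\lambda=\lambda^p_k(Z,\omega_w)$. Theorem \ref{gap} gives $\lambda\ge c/w_1$, and
\eqref{count} gives $k\le C\mathcal V(\lambda)$. Hence $\lambda^0_k(T_w)\le K\lambda$ for a
fixed large $K$.

For the other inequality, let $\phi$ be a non-constant eigenfunction. Then $\phi\,\omega^j$
for $j\le m$ and $d\phi\wedge\omega^j$ for $j<m$ are eigenforms with the same eigenvalue.
So $\lambda_k^p\le\lambda_k^0$, and it suffices to treat functions.

Put $\lambda=\lambda_k^0(T_w)$. Let $i$ be the last index with $\lambda w_i\ge1$, and let
$\pi=(F_1,\dots,F_i)$. Near a general point of $\pi(Z)$ choose a coordinate cube $Q$ over
which $\pi$ is a submersion. Arrange that for each $j\le i$ the first $n_j$ coordinates are
coordinates on the image of $(F_1,\dots,F_j)$. On $Q$ the form $\sum_{j\le i}w_ju_j$ is
then uniformly equivalent to a flat metric with $2m_j$ sides of length $\sqrt{w_j}$.

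The quotient metrics induced by $\omega_w$ on the tangent spaces of $Q$ are also uniformly
equivalent to it, because the remaining weights are at most $w_i$. All fibres over $Q$ have
the same volume. So for $\phi\in C_c^\infty(Q)$, the Rayleigh quotient of $\phi\circ\pi$ is
comparable to the flat Rayleigh quotient of $\phi$. For all large $K$ this gives at least
$cK\mathcal V(\lambda)$ eigenvalues below $K\lambda$. Since $k+1\le C\mathcal V(\lambda)$,
we obtain $\lambda_k^0(Z,\omega_w)\le K\lambda$ for a fixed $K$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
Enlarge $\mathcal C$ by a very ample class, and represent multiples of its non-zero
generators by forms $u_i$ as in \eqref{omega}. Replacing $\omega$ by
$\omega+\delta\sum u_i$ and letting $\delta\to0$, we may assume that
$\omega=\omega_w+D\varphi$ with all $w_i>0$. Scale so that $\max w_i=w_1=1$. Then
$|[\omega]|$ is comparable to $1$.

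We use the form of Ko{\l}odziej's estimate in \cite[Theorem A]{DGG}. It bounds
$\osc\varphi$ in terms of $m$, $q$, $K$ and any constants $\beta,A>0$ such that
$\int e^{-\beta(\psi-\sup\psi)}\Omega\le A$ for all $\omega_w$-plurisubharmonic $\psi$.
Since $\omega_w\le\sum u_i$, such constants can be chosen independently of $w$. Theorem
\ref{gap} and Lemma \ref{potential} now give the lower bound in (1). The upper bound is the
Bourguignon-Li-Yau inequality for the non-constant map $F_1$, in the form proved in
\cite{Kok}:
$$\lambda_1^p\le\lambda_1^0\le
C\int_Zu_1\wedge\omega^{m-1}\Big/\int_Z\omega^m\le C .$$

All Ricci-flat K\"ahler forms on $Z$ have the same normalized volume form. So (1) shows
that $\lambda_1^p$ is comparable to $\lambda_1^0$. For non-negative Ricci curvature,
$\lambda_1^0\operatorname{diam}^2$ lies between two positive constants that depend only on
the dimension \cite{Che,LY}. This proves (2).

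Finally, the normalized K\"ahler-Ricci flow has the form
$e^{-t}\omega_0+(1-e^{-t})\chi+D\varphi_t$. Here $\chi$ is a multiple of the pullback of
$\FS$ by a pluricanonical map, and $\varphi_t$ is uniformly bounded \cite{ST}. The form
$\omega_0$ is bi-Lipschitz to the pullback of $\FS$ by an embedding. The last assertion
thus follows from Theorem \ref{gap}, \cite{Dod} and Lemma \ref{potential}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bei} F. Bei, \emph{Degenerating Hermitian metrics and spectral geometry of the
canonical bundle}, Adv. Math. 328 (2018).

\bibitem{BPV} F. Bei, P. Piazza, B. Vertman, \emph{Stability of $L^2$-invariants on
stratified spaces}, arXiv:2310.05721.

\bibitem{BL} J. Br\"uning, M. Lesch, \emph{On the spectral geometry of algebraic curves},
J. Reine Angew. Math. 474 (1996).

\bibitem{Cao} J. Cao, \emph{Asymptotics of small eigenvalues on degenerations of K\"ahler
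manifolds}, arXiv:2605.08023.

\bibitem{CKS} E. Cattani, A. Kaplan, W. Schmid, \emph{Degeneration of Hodge structures},
Ann. of Math. 123 (1986).

\bibitem{Che} S.-Y. Cheng, \emph{Eigenvalue comparison theorems and its geometric
applications}, Math. Z. 143 (1975).

\bibitem{CC} B. Colbois, G. Courtois, \emph{A note on the first nonzero eigenvalue of the
Laplacian acting on $p$-forms}, Manuscripta Math. 68 (1990).

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular
K\"ahler-Einstein metrics}, J. Eur. Math. Soc. 25 (2023).

\bibitem{Dod} J. Dodziuk, \emph{Eigenvalues of the Laplacian on forms}, Proc. Amer. Math.
Soc. 85 (1982).

\bibitem{For} R. Forman, \emph{Spectral sequences and adiabatic limits}, Comm. Math. Phys.
168 (1995).

\bibitem{Gro} M. Gromov, \emph{Spectral geometry of semi-algebraic sets}, Ann. Inst.
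Fourier 42 (1992).

\bibitem{GPSS} B. Guo, D. H. Phong, J. Song, J. Sturm, \emph{Sobolev inequalities on
K\"ahler spaces}, arXiv:2311.00221.

\bibitem{HS} M. Hilsum, G. Skandalis, \emph{Invariance par homotopie de la signature \`a
coefficients dans un fibr\'e presque plat}, J. Reine Angew. Math. 423 (1992).

\bibitem{Kok} G. Kokarev, \emph{Bounds for Laplace eigenvalues of K\"ahler metrics},
arXiv:1801.02276.

\bibitem{Kun} K. K\"unnemann, \emph{Some remarks on the arithmetic Hodge index
conjecture}, Compositio Math. 99 (1995).

\bibitem{LT} P. Li, G. Tian, \emph{On the heat kernel of the Bergmann metric on algebraic
varieties}, J. Amer. Math. Soc. 8 (1995).

\bibitem{LY} P. Li, S.-T. Yau, \emph{Estimates of eigenvalues of a compact Riemannian
manifold}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem{Liu} H. Liu, \emph{Spectral estimates for compact Riemann surfaces via K\"ahler
potentials}, arXiv:2609.14333.

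\bibitem{Lott} J. Lott, \emph{Collapsing and the differential form Laplacian: the case of
a smooth limit space}, Duke Math. J. 114 (2002).

\bibitem{MM} R. Mazzeo, R. Melrose, \emph{The adiabatic limit, Hodge cohomology and
Leray's spectral sequence for a fibration}, J. Differential Geom. 31 (1990).

\bibitem{SZ} B. Shiffman, S. Zelditch, \emph{Distribution of zeros of random and quantum
chaotic sections of positive line bundles}, Comm. Math. Phys. 200 (1999).

\bibitem{ST} J. Song, G. Tian, \emph{Bounding scalar curvature for global solutions of the
K\"ahler-Ricci flow}, Amer. J. Math. 138 (2016).

\bibitem{Tos} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics},
J. Differential Geom. 84 (2010).

\end{thebibliography}

\end{document}
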